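\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\GR}{\mathcal{GR}^{\bfv}_{V}}
\newcommand{\GRo}{\mathcal{GR}^{\bfv}_{V,0}}
\newcommand{\Cb}{\mathbb{C}_p^\flat}
\newcommand{\Ob}{\cO^\flat}
\newcommand{\gen}[1]{\langle\Phi(#1)\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ob}{ob}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

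\begin{document}
\title{Every projective scheme is a Kisin variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Notations}

Let $p>2$ be a prime and let $K$ be a finite extension of $\Q_p$ with residue field $k$, ramification index $e$ and residue degree $f$. We choose a uniformizer $\pi$, with Eisenstein polynomial $E(u)\in W(k)[u]$, and a compatible system $\pi^\flat$ of $p$-power roots of $\pi$. These roots generate an extension $K_\infty$ of $K$. Our coefficients are the integers $\cO$ of a finite extension of $\Q_p$ containing all conjugates of $K$, with uniformizer $\varpi$ and residue field $\F$.

A \emph{coefficient ring} is a complete noetherian local $\cO$-algebra $R$ with finite residue field. We put
\[\fS_R=(W(k)\otimes_{\Z_p}R)[[u]]=\prod_{\tau:k\to\F}R[[u]].\]
Let $\sigma$ be the $R$-linear Frobenius of $W(k)\otimes R$ and $\phi$ its extension to $\fS_R$ with $\phi(u)=u^p$. A \emph{Kisin module} over $R$ is a finite free $\fS_R$-module $\fM$ with a $\phi$-linear endomorphism $\Phi$, such that the span $\gen{\fM}$ of its image contains $E(u)^h\fM$ for some $h$. It defines a representation $V(\fM)$ of $G_{K_\infty}$ on a free $R$-module. We use the covariant functor, so that $V(\fM)=(\fM\otimes W(\Cb))^{\Phi=1}$ if $R$ is finite over $\Z_p$; here $u\mapsto[\pi^\flat]$. The cyclotomic character has Hodge--Tate weight $-1$.

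Let $V$ be a continuous representation of $G_K$ on a $d$-dimensional $\F$-vector space and let $(M,\Phi)$ be the \'etale $\phi$-module over $\fS_\F[1/u]$ of $V|_{G_{K_\infty}}$. A \emph{Hodge type} $\bfv$ with weights in $[0,h]$ consists of integers $0\leq v_{\psi,1}\leq\dots\leq v_{\psi,d}\leq h$ for every $\psi:K\to\cO[1/p]$. In \cite{Ki08} Kisin constructs the reduced, $\cO$-flat quotient $R^\bfv_V$ of the framed deformation ring of $V$ which parametrizes crystalline lifts of type $\bfv$, and he shows that $R^\bfv_V[1/p]$ is regular. By (\cite{Ki08}, 1.5.1, 1.6.4), the Kisin modules $\fM$ with $E(u)^h\fM\subset\gen{\fM}$ in the $\phi$-module of the universal lift form a projective $R_V^\bfv$-scheme. Its $\cO$-flat part
\[\GR\longrightarrow\Spec R^\bfv_V\]
is an isomorphism after inverting $p$. The fiber $\GRo$ over the closed point is a closed subscheme of the affine Grassmannian of lattices in $M$. For $h=1$ it is the moduli space of finite flat models of $V(1)$ of the given type from \cite{Ki09}, called a Kisin variety in \cite{PR}. We use this name for all $h$.

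These schemes are studied because they control the components of $R^\bfv_V$, and in small dimension they are rather simple. For $h=1$, $d=2$ and $k=\F_p$, Hellmann \cite{He1} determines their connected components and shows that, apart from one class of representations, the irreducible components are Schubert varieties. For $h=1$ and $\End_{G_K}(V)=\F$, Kisin conjectured that the connected components are separated by the ranks of the multiplicative and \'etale parts (\cite{Ki09}, 2.4.16). Cases with $d=2$ are proved in \cite{Ki09}, \cite{Im} and \cite{He2}. The conjecture needs a modification for reducible $V$ by \cite{He1}. Chen and Nie \cite{CN} prove further cases and give counterexamples with $V$ irreducible. For larger $h$, resolutions of this kind are studied by Bartlett \cite{Ba1}, for $e=1$ and $h=p$, and by Bartlett, Le Hung and Levin \cite{BLL}.

In this paper we determine which schemes occur if $d$ is arbitrary. As soon as one leaves the range $eh\leq p-1$ of Raynaud and Fontaine--Laffaille, the answer is: all of them.

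We call a lattice $\fM\subset M$ \emph{decomposable} if there are an integer $c\geq0$ and a sub-$\phi$-module $0\neq M'\neq M$ such that $\fM'=\fM\cap M'$ satisfies
\begin{equation}\label{HN}
u^c\fM'\subset\gen{\fM'},\qquad \Phi(\fM/\fM')\subset u^c(\fM/\fM').
\end{equation}
Examples are the $\bfv$-ordinary lattices of \cite{He1} and the lattices with a proper nonzero multiplicative subobject or \'etale quotient.

\begin{theo}\label{main}
Assume $eh\geq p$ and let $X$ be any projective $\F$-scheme. There exist a representation $V$ of $G_K$ over $\F$ and a Hodge type $\bfv$ with weights in $[0,h]$ with the following properties.

\noindent (i) There is an isomorphism of $\F$-schemes $\GRo\cong X$.

\noindent (ii) The complete local rings of $\GR$ at its closed points are power series rings over unramified extensions of $\cO$.

\noindent (iii) $\End_{G_{K_\infty}}(V)=\F$, and no point of $\GRo$ with values in a finite extension of $\F$ is decomposable.
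\end{theo}

The scheme $X$ may be disconnected, non-reduced or empty. The theorem applies to finite flat group schemes over any $K$ with $e\geq p$, and to crystalline representations of $G_{\Q_p}$ with weights in $[0,p]$. The bound on $eh$ is optimal, by the following variant of Raynaud's theorem.

\begin{prop}\label{small}
Assume $eh\leq p-1$, $d\geq2$ and $\End_{G_{K_\infty}}(V)=\F$. Then $\GRo$ is empty or equal to $\Spec\F$.
\end{prop}

For finite flat representations the endomorphisms over $G_K$ and over $G_{K_\infty}$ agree (\cite{Br}, Thm. 3.4.3). Hence Kisin's conjecture holds over a given field $K$ if and only if $e\leq p-1$. By (iii) it cannot be repaired by removing the decomposable lattices, as is done in dimension two. Because of (ii), the topology of $X$ is visible in characteristic zero.

\begin{cor}\label{coh}
In Theorem $\ref{main}$ the irreducible components of $\Spec R^\bfv_V$ are in bijection with the connected components of $X$. For all $i$ and all $m$ prime to $p$ there are Galois equivariant isomorphisms
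\[H^i_{\text{\rm\'et}}\bigl(\Spec(R^\bfv_V\otimes_\cO\bar\Q_p),\Z/m\bigr)\cong H^i_{\text{\rm\'et}}(X\otimes_\F\bar\F,\Z/m).\]
\end{cor}

The construction is explicit. The representation $V$ is specified by a matrix $G\cdot\mathrm{diag}(u^{\nu_i})$ of $\Phi$, with $G$ constant and $\nu_i\in\{0,1,2\}$. This limits what one can expect from a general criterion for the existence of crystalline lifts.

\begin{cor}\label{NP}
Fix $K$, $\cO$ and $h$ with $eh\geq p$. Given $V$ in this form and $\bfv$ with weights in $[0,h]$, it is NP-hard to decide whether $V$ has a crystalline lift of type $\bfv$ over $\bar\Z_p$. It is $\#$P-hard to count the irreducible components of $\Spec R_V^\bfv$.
\end{cor}

Our representations are reducible, their dimension grows with $X$, and the types $\bfv$ have repeated weights. We make no claim about irreducible $V$ or about regular weights.

Theorem \ref{main} is an instance of Murphy's law in the spirit of Vakil \cite{Va}. It starts from the fact, due to Huisgen-Zimmermann, Hille, Van den Bergh and Reineke, that every projective variety is a quiver Grassmannian (see \cite{Re}, \cite{Ri}). The main new step is in section 3, where we find a $\phi$-module in which two inequalities on elementary divisors force a lattice to come from a subrepresentation of a Kronecker module. In section 4 we lift these lattices to crystalline representations. There we approximate Kisin's monodromy condition by its leading term, an idea taken from \cite{LLLM}, and we use a rigidity property of the Galois action in the manner of \cite{GLS}, \cite{Ba1} and \cite{Ba2}. For $e=1$ and cyclotomic-free $V$, smoothness as in (ii) is due to Bartlett \cite{Ba1}. Theorem \ref{main} and its corollaries are proved in section 5, and Proposition \ref{small} in section 6.

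\section{Some notations for lattices and quadrics}

In this section and the next, $R$ denotes a finite local $\F$-algebra. We write $k_R=k\otimes_{\F_p}R=\prod_\tau R$ and $M_R=M\otimes_\F R$. The rank of a projective $k_R$-module is a function of $\tau$. Recall that over $R$ every injection of finite free modules splits.

A \emph{lattice} is a free $k_R[[u]]$-submodule $\fM\subset M_R$ with $\fM[1/u]=M_R$. It has \emph{height} $\leq c$ if $u^c\fM\subset\gen{\fM}\subset\fM$. For $\nu=(\nu_1\leq\dots\leq\nu_d)$ put $u^\nu=\mathrm{diag}(u^{\nu_i})$.

\begin{defn}
A lattice has \emph{type} $\nu$ if the matrix of $\Phi$ lies in $GL_d(\fS_R)\,u^\nu\, GL_d(\fS_R)$. It is \emph{constant of type} $\nu$ if in some basis this matrix is $Gu^\nu$ with $G\in GL_d(k_R)$. If $R$ is a field, it has \emph{type} $\leq\nu$ if for all $i$ the $i\times i$ minors of the matrix are divisible by $u^{\nu_1+\dots+\nu_i}$, the quotient being a unit for $i=d$.
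\end{defn}

A constant change of basis transforms $Gu^\nu$ into $u^\nu\sigma(G)$. If $\fM$ has type $\nu$, or if $R$ is a field and $\fM$ has type $\leq\nu$, and if $\nu_1\geq0$, then $\fM$ has height $\leq\nu_d$. Moreover $\mathcal{Q}_c=\fM/(u^c\fM+\gen{\fM})$ is then a projective $k_R$-module, and
\begin{equation}\label{Qc}
\rk\mathcal{Q}_c\geq\sum_i\min(\nu_i,c).
\end{equation}
This follows from the identity $\sum_i\min(\nu_i,c)=\min_j(\nu_1+\dots+\nu_j+(d-j)c)$, applied to $\nu$ and to the elementary divisors of $\Phi$.

\begin{lem}\label{root}
Let $\fM$ be a lattice, $z\in M_R$ and $0\leq j<p$. If $u^j\Phi(z)\in\gen{\fM}$, then $z\in\fM$.
\end{lem}
\begin{proof}
The map $\Phi$ is injective, $M_R=\bigoplus_{j<p}u^j\Phi(M_R)$ and $\gen{\fM}=\bigoplus_{j<p}u^j\Phi(\fM)$.
\end{proof}

Now let $X$ be a projective $\F$-scheme. After a Veronese embedding, $X$ is cut out as a scheme by quadrics in the space $\mathbb{P}(A)$ of lines in an $\F$-vector space $A$ of dimension $r\geq2$. Let $B_0\subset A\otimes A$ be the space of symmetric tensors annihilated by these quadrics. Fix a basis $e_1,\dots,e_r$ of $A$, put $t=\sum e_j\otimes e_j$ and define
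\[B=B_0\oplus\F t\ \subset\ (A\otimes A)\oplus(A\otimes A)=A\otimes\F^{2r},\qquad s=\dim B.\]
We denote the $2r$ coordinates of this inclusion by $\alpha_2,\dots,\alpha_{2r+1}:B\to A$. The following is a version of the realization of $X$ as a quiver Grassmannian (compare \cite{Ri}).

\begin{lem}\label{kron}
\noindent (i) Let $\ell\subset A\otimes R$ and $\ell'\subset B\otimes R$ be direct summands of rank one. Then $\alpha_i(\ell')\subset\ell$ for all $i$ if and only if $\ell\in X(R)$ and $\ell'=\ell^{\otimes2}\subset B_0\otimes R$.

\noindent (ii) If $R$ is a field and $g$ is an endomorphism of $A\otimes R$ such that $g\otimes1$ preserves $B\otimes R$, then $g$ is a scalar.
\end{lem}
\begin{proof}
\noindent\emph{(i)} Assume $\alpha_i(\ell')\subset\ell$ for all $i$ and let $(z,\lambda t)$ generate $\ell'$. Then $\lambda e_j\in\ell$ for all $j$. Thus $\lambda$ kills the nonzero free module $(A\otimes R)/\ell$, and $\lambda=0$. The symmetric tensor $z$ lies in $\ell\otimes A$, hence in $\ell\otimes\ell$, and it generates this module. Finally $\ell\otimes\ell\subset B_0\otimes R$ means that the quadrics vanish on $\ell$. The converse is clear.

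\noindent\emph{(ii)} The second component gives $(g\otimes1)t\in Rt$.
\end{proof}

\section{The $\phi$-module attached to a projective scheme}

Choose an integer $n\geq2r+3$ prime to $f$ and put $d=nr+2s$. Write $A_R=k_R\otimes_\F A$, $B_R=k_R\otimes_\F B$ and $D_R=A_R^n\oplus B_R^2$. The inclusions of the summands of $D_R$ are denoted by $a_0,\dots,a_{n-1},b_0,b_1$. We let $M=D_\F((u))$, where $\Phi$ is given by
\begin{equation}\label{defPhi}
\begin{aligned}
\Phi(a_i(x))&=a_{i+1}(\sigma x)\quad(i<n-1), &\Phi(b_0(y))&=b_1(\sigma y)+\sum_{i=2}^{2r+1}a_i(\alpha_i\sigma y),\\
\Phi(a_{n-1}(x))&=u\,a_0(\sigma x), &\Phi(b_1(y))&=u^2b_0(\sigma y).
\end{aligned}
\end{equation}
We consider the two lattices
\[\fM^+_R=D_R[[u]],\qquad\fM^-_R=u\fM^+_R+b_1(B_R),\]
and often omit the index $R$. The lattice $\fM^+$ is constant, of a type with entries $0,1,2$. If $z\in\fM^+$ and $x$ is the $a_0$-component of its constant term, then (\ref{defPhi}) yields
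\begin{equation}\label{Phin}
\Phi^n(z)\equiv u\,a_0(\sigma^nx)\mod u^p\fM^+.
\end{equation}
In particular $\Phi$ is topologically nilpotent on $\fM^+$.

\subsection{The extremal lattices}
\begin{lem}\label{sandwich}
\noindent (i) Every $\Phi$-stable lattice $\fM\subset M_R$ is contained in $\fM^+$.

\noindent (ii) If $\fM$ has height $\leq p$, then $\fM^-\subset\fM$. If moreover $a_0(\sigma x)+b_0(\sigma y)\in\fM$ with $x\in A_R$, $y\in B_R$, then $a_{n-1}(x)\in\fM$.
\end{lem}
\begin{proof}
\noindent\emph{(i)} Let $z\in\fM$ have minimal $u$-adic order $m$ and suppose $m<0$. By (\ref{defPhi}) and $p\geq 3$, the order of $\Phi(z)$ is at most $pm+2\leq m$. Hence both inequalities are equalities. This forces the leading coefficient of $z$ into $b_1(B_R)$, and that of $\Phi(z)$ into $b_0(B_R)$. As $\Phi(z)$ is again of minimal order, this is a contradiction.

\noindent\emph{(ii)} Suppose $u^m\fM^+\subset\fM$. For $z\in\fM^+$ we find $u^{p+m}\Phi(z)\in u^p\fM\subset\gen{\fM}$, and so $u^{1+\lfloor m/p\rfloor}z\in\fM$ by Lemma \ref{root}. Since $1+\lfloor m/p\rfloor<m$ for $m\geq2$, it follows that $u\fM^+\subset\fM$. Now $u^{p-1}\Phi(b_1(y))=u^p\cdot ub_0(\sigma y)$ lies in $\gen{\fM}$, so that $b_1(y)\in\fM$. The last claim follows in the same way from
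\[u^{p-1}\Phi(a_{n-1}(x))=u^p\bigl(a_0(\sigma x)+b_0(\sigma y)\bigr)-u^{p-2}\Phi(b_1(y)).\qedhere\]
\end{proof}

\subsection{The lattices of type $\mu$}
Let $\mu=(\mu_1\leq\dots\leq\mu_d)$ be the following sequence; for $p=3$ the third and fourth multiplicities are added.
\[\begin{array}{c|ccccc}
\text{entry}&0&1&2&p-1&p\\ \hline
\text{multiplicity}&n&s&1&(n-1)(r-1)&r+s-2
\end{array}\]
For $\ell\in X(R)$ we define
\[\fM_\ell=\fM^-\oplus\bigoplus_{i=0}^{n-1}a_i(k\otimes\ell)\oplus b_0(k\otimes\ell^{\otimes2}).\]
The same formula makes sense over any $\F$-algebra. It defines a proper monomorphism, hence a closed immersion, of $X$ into the affine Grassmannian of $M$.

\begin{theo}\label{lattices}
\noindent (i) For $\ell\in X(R)$ the lattice $\fM_\ell$ is constant of type $\mu$.

\noindent (ii) Let $\fM\subset M_R$ be a lattice. Assume that $\fM$ has type $\mu$, or that $R$ is a field and $\fM$ has type $\leq\mu$. Then $\fM=\fM_\ell$ for a unique $\ell\in X(R)$.
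\end{theo}
\begin{proof}
\noindent\emph{(i)} Choose decompositions $A\otimes R=\ell\oplus A'$ and $B\otimes R=\ell^{\otimes2}\oplus B'$. On $B'$ write $\alpha_i=\beta_i+\gamma_i$, with values in $\ell$ and $A'$ respectively. Then $\fM_\ell$ has a basis consisting of elements
\[a_i(x),\quad ua_i(x'),\quad b_0(y),\quad b_1(y),\quad b_1(y'),\quad b'(y')=ub_0(y')-\sum_iua_{i-1}(\gamma_iy'),\]
where $x,x',y,y'$ run through bases of $\ell,A',\ell^{\otimes2},B'$. We have
\begin{align*}
\Phi(ua_i(x'))&=u^{p-1}\cdot ua_{i+1}(x')\quad(i<n-1),\qquad \Phi(ua_{n-1}(x'))=u^p\cdot ua_0(x'),\\
\Phi(b'(y'))&=u^p\Bigl(b_1(y')+\sum_ia_i(\beta_iy')\Bigr),\\
\Phi(b_1(y'))&=u\Bigl(b'(y')+\sum_iua_{i-1}(\gamma_iy')\Bigr).
\end{align*}
The images of $a_i(x)$, $b_0(y)$ and $b_1(y)$ are given by (\ref{defPhi}), where $\alpha_iy\in\ell$. Thus the image of each basis vector is a power of $u$ times a constant combination of basis vectors. These combinations again form a basis, and the exponents are the entries of $\mu$.

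\noindent\emph{(ii)} Consider the submodules
\[U_1=a_0(A_R)\ \subset\ U_2=a_0(A_R)\oplus b_0(B_R)\ \subset\ U=\bigoplus_ia_i(A_R)\oplus b_0(B_R)\]
of $D_R$. By Lemma \ref{sandwich} we have $\fM=\fM^-\oplus W$ for a $k_R$-submodule $W\subset U$. The quotient $U/W=\fM^+/\fM$ is the kernel of the surjection $M_R/\fM\to M_R/\fM^+$ of flat $R$-modules, so $W$ is a direct summand. We claim:

\noindent\emph{(a) $W$ has rank $n+1$.}

\noindent\emph{(b) For $c=1,2$ the module $W\cap U_c$ is projective of rank $\geq c$.}

We first deduce the theorem from these claims. Write $W\cap U_1=a_0(\Lambda)$. Since $\fM$ is $\Phi$-stable, $W$ contains $a_i(\sigma^i\Lambda)$ for all $i<n$. Hence
\begin{equation}\label{tight}
W\supset(W\cap U_2)\oplus\bigoplus_{i=1}^{n-1}a_i(\sigma^i\Lambda).
\end{equation}
The right hand side is a direct summand of rank at least $2+(n-1)=\rk W$. Therefore (\ref{tight}) is an equality, $\rk\Lambda=1$ and $\rk(W\cap U_2)=2$. Lemma \ref{sandwich} (ii) now gives $\sigma^{-1}\Lambda\subset\sigma^{n-1}\Lambda$, that is $\sigma^n\Lambda=\Lambda$. As $n$ is prime to $f$, we get $\sigma\Lambda=\Lambda$, and so $\Lambda=k\otimes\ell$ for a line $\ell\subset A\otimes R$.

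If $a_0(x)+b_0(y)\in W$, then applying $\Phi$ shows that $a_1(\sigma x)+\sum_{i\geq2}a_i(\alpha_i\sigma y)\in W$. By the equality (\ref{tight}) this means that $x\in\Lambda$ and $\alpha_iy\in\Lambda$ for all $i$. Consequently $W\cap U_2=a_0(\Lambda)\oplus b_0(\Lambda')$, where $\Lambda'$ has rank one and $\alpha_i(\Lambda')\subset\Lambda$. Applying Lemma \ref{kron} to each $\tau$-component of $\Lambda'$, we find $\ell\in X(R)$ and $\Lambda'=k\otimes\ell^{\otimes2}$.

\emph{Proof of (a):} We may assume that $R$ is a field. Let $q_\tau$ be the rank of $U/W$ at $\tau$ and put $q=nr+s-n-1$. If $\Phi$ maps the $\tau'$-component to the $\tau$-component, then $\fM/\gen{\fM}$ has rank $r+2s+pq_{\tau'}-q_\tau$ at $\tau$. This number equals $\sum\mu_i=r+2s+(p-1)q$. Hence $q_\tau-q=p(q_{\tau'}-q)$ for all $\tau$, which implies $q_\tau=q$.

\emph{Proof of (b):} For $w\in U$ write $\Phi(w)=\Phi_0(w)+u\Phi_1(w)$ with $\Phi_j(w)\in D_R$. The kernel of $\Phi_0$ is $a_{n-1}(A_R)$. The map $\Phi_1$ has values in $U_1$ and maps this kernel bijectively onto $U_1$. The image of $\Phi_0$ meets $U_1$ trivially. Put $B^{(1)}=0$, $B^{(2)}=B_R$ and consider the $k_R$-linear map
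\begin{align*}
\theta_c:\ W\oplus(\sigma^*W)^{c}\oplus B^{(c)}&\longrightarrow\fM^+/u^c\fM^-,\\
(w,w_0,\dots,w_{c-1},y)&\longmapsto u^cw+\sum_{j<c}u^j\Phi(w_j)+u^2b_0(y).
\end{align*}
Since $p\geq3$, we have $u^2b_0(B_R)\subset\gen{\fM^-}\subset u^2b_0(B_R)+u^3\fM^+$. Hence the cokernel of $\theta_c$ is $\fM^+/(u^c\fM+\gen{\fM})$. This is an extension of $U/W$ by $\mathcal{Q}_c$, and so it is projective. Therefore $\ker\theta_c$ is projective, and counting ranks gives
\[\rk\mathcal{Q}_c=c(d-n-1)-\rk B^{(c)}+\rk\ker\theta_c.\]
On the other hand (\ref{Qc}) reads $\rk\mathcal{Q}_1\geq d-n$ and $\rk\mathcal{Q}_2\geq2d-2n-s$. Thus $\rk\ker\theta_c\geq c$.

It remains to see that the first projection identifies $\ker\theta_c$ with $W\cap U_c$. For $c=1$, comparing coefficients shows that the kernel is defined by the conditions $w_0=a_{n-1}(x)$ and $w=-a_0(\sigma x)$ for some $x$. For $c=2$, the coefficients of $1$ and $u$ give $\Phi_0(w_0)=0$ and $\Phi_1(w_0)+\Phi_0(w_1)=0$. This is equivalent to $w_0=0$ and $w_1=a_{n-1}(x)$ for some $x$. The coefficient of $u^2$ then gives $w=-a_0(\sigma x)-b_0(y)$. In both cases $w$ lies in $W\cap U_c$ and determines the other entries. Conversely every $w\in W\cap U_c$ occurs, since the required element $a_{n-1}(x)$ belongs to $W$ by Lemma \ref{sandwich} (ii).
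\end{proof}

\subsection{Endomorphisms and subobjects}
\begin{prop}\label{brick}
Let $R=\F'$ be a finite extension of $\F$.

\noindent (i) Every endomorphism of $(M_{\F'},\Phi)$ is a scalar in $\F'$.

\noindent (ii) For $\ell\in X(\F')$ the lattice $\fM_\ell$ is not decomposable.
\end{prop}
\begin{proof}
\noindent\emph{(i)} An endomorphism $\theta$ preserves $\fM^+$, by Lemma \ref{sandwich} (i) applied to $\fM^++\theta\fM^+$. For $z\in\fM^+$ write $z=z_0+z_+$ with $z_0\in D_R$ and $z_+\in u\fM^+$.

Let $x\in A\otimes\F'$ and $z=\theta(a_0(x))$. Then $\Phi^n(z)=uz$, and (\ref{Phin}) gives $z_0=a_0(x_0)$ with $\sigma^nx_0=x_0$, that is $x_0\in A\otimes\F'$. Hence also $\Phi^n(z_+)=uz_+$, and comparing orders gives $z_+=0$. So there is an endomorphism $g$ of $A\otimes\F'$ with $\theta a_i=a_ig$ for all $i$.

Let $y\in B\otimes\F'$ and $z=\theta(b_0(y))$. By (\ref{defPhi}),
\[\Phi^2(z)-u^2z=\sum_ia_{i+1}(g\alpha_iy)\in D_R.\]
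The coefficient of $u^2$ in $\Phi^2(z)$ is $b_0(\sigma^2y_0)$, where $y_0$ is the $b_0$-component of $z_0$. Hence $z_0=b_0(y_0)$ with $\sigma^2y_0=y_0$, and $\Phi^2(z_0)-u^2z_0=\sum_ia_{i+1}(\alpha_iy_0)$. Thus $\Phi^2(z_+)-u^2z_+$ is constant, which forces $z_+=0$ and $g\alpha_iy=\alpha_iy_0$ for all $i$. By Lemma \ref{kron} (ii), $g$ is a scalar $\lambda$. Then $y_0=\lambda y$, and $\theta=\lambda$.

\noindent\emph{(ii)} Let $M_A$ be the sub-$\phi$-module spanned by the $a_i(A_R)$, let $M_B=M_{\F'}/M_A$, and let $\fM_B^+$ be the image of $\fM^+$ in $M_B$. Suppose that (\ref{HN}) holds for $\fM=\fM_\ell$. The case $c=0$ is excluded by topological nilpotence.

Assume $c=1$. The image $\fN\subset\fM^+_B$ of $\fM'$ satisfies $u\fN\subset\gen{\fN}\subset\gen{\fM_B^+}$. Hence $\fN\subset b_1(B_R)+u\fM_B^+$. Then $\gen{\fN}\subset u^2\fM^+_B$, and so $\fN\subset u\fM_B^+$. As $\fN\subset u^m\fM^+_B$ implies $\fN\subset u^{pm-1}\fM_B^+$, we get $\fN=0$. So the image of $\fM$ in $M_B$ is a quotient of $\fM/\fM'$, and $\Phi$ maps it into $u\fM^+_B$. This fails for $b_0(y)$ with $0\neq y\in\ell^{\otimes2}$.

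Assume $c\geq2$. The image $\fN$ of $\fM$ in $M_{\F'}/(M'+M_A)$ satisfies $\Phi(\fN)\subset u^2\fN$ and contains the image of $b_1$. By (\ref{defPhi}) we find successively that the images of $b_0$, $b_1$, $u^2b_0$ lie in $\fN$, $u^2\fN$, $u^{2p}\fN$. Hence $\fN=u\fN$, and $\fN=0$. Thus $M_{\F'}/M'$ is a nonzero quotient of $M_A$. But $M_A$ is a sum of $r$ copies of the module defined by $\Phi^n=u$. The Galois representation of the latter is tame with $n$ distinct inertial characters, so $M_A$ is semisimple. We obtain a nonzero endomorphism $M_{\F'}\to M_{\F'}/M'\hookrightarrow M_A$ which is not surjective, contradicting (i).
\end{proof}

\section{Crystalline lifts of constant lattices}

From now on until section 6 we assume $eh\geq p$. For each $\tau$ we can then choose embeddings $\psi_{\tau,1},\dots,\psi_{\tau,p}$ of $K$ above $\tau$ such that none occurs more than $h$ times. For $0\leq j\leq p$ let $P_j\in\fS_\cO$ have $\tau$-component $\prod_{l\leq j}(u-\psi_{\tau,l}(\pi))$. For $\nu$ with entries in $[0,p]$ put
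\[\Delta_\nu=\mathrm{diag}(P_{\nu_1},\dots,P_{\nu_d})\equiv u^\nu\mod\varpi.\]
The orders of vanishing of the $P_{\nu_i}$ at the points $\psi(\pi)$ form a Hodge type $\bfv(\nu)$ with weights in $[0,h]$.

A Kisin module $\fM$ over a coefficient ring $R$ has \emph{type} $\nu$ if in some basis $\Phi$ has the matrix $\Delta_\nu Y$ with $Y\in GL_d(\fS_R)$. It is \emph{nilpotent} if $\Phi$ is nilpotent on $\fM/(\fm_R,u)\fM$. A \emph{point} of $R$ is an $\cO$-homomorphism to the integers $\cO'$ of a finite extension of $\cO[1/p]$. If $R$ is reduced and $\cO$-flat, an element of $R$ which vanishes at all points is zero. In this case we call $\fM$ \emph{crystalline} if $V(\fM\otimes_R\cO')[1/p]$ extends to a crystalline representation of $G_K$ for every point.

We use the following two results. A prime denotes $d/du$.

\smallskip
\noindent\textbf{(K)} (\cite{Ki06}, 1.3 and 2.1; see also \cite{LLLM}, 7.1.) The functor $V(-)$ on Kisin modules over $\cO'$ is fully faithful, and so is the restriction of crystalline representations to $G_{K_\infty}$. Let $\fM$ be a Kisin module over $\cO'$ with matrix $\Gamma$. The equation
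\begin{equation}\label{mono}
N=-u\Gamma'\Gamma^{-1}+p\,\Gamma\phi(N)\Gamma^{-1}
\end{equation}
has a unique solution in matrices of formal power series over $W(k)\otimes\cO'[1/p]$ with $N(0)=0$. It is meromorphic on the open unit disc, with poles only at zeros of the $\phi^i(E)$, $i\geq0$. The module $\fM$ is crystalline if and only if these poles are at most simple. By (\ref{mono}) it suffices to test this at the zeros of $E$. The weights at $\psi$ are then the exponents of the elementary divisors of $\Gamma$ at $u=\psi(\pi)$.

\smallskip
\noindent\textbf{(G)} (\cite{GLS}; in this form \cite{Ba1}, 2.1.) Let $\Ob$ be the valuation ring of $\Cb$, let $\epsilon$ generate $\Z_p(1)$, and put $\xi=[\pi^\flat]\,\phi^{-1}([\epsilon]-1)\in W(\Ob)$. If $\fM$ is the Kisin module of a $G_K$-stable lattice in a crystalline representation with weights $\geq0$, then the diagonal action of $G_K$ on $V(\fM)\otimes W(\Cb)=\fM\otimes W(\Cb)$ satisfies
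\begin{equation}\label{div}
(g-1)\fM\subset\fM\otimes\xi W(\Ob)\qquad\text{for all }g\in G_K.
\end{equation}

\subsection{The monodromy condition}
Fix $\nu$ with entries in $[0,p]$ and put $\Delta=\Delta_\nu$. In each $\tau$-component write $EP_{\nu_i}/P_{\nu_j}=H_{ij}/Q_{ij}$ with coprime monic polynomials, and let $m_{ij}=\deg Q_{ij}$. We suppress $\tau$ from the notation. If $\nu_i\geq\nu_j$, then $m_{ij}=0$. Otherwise $m_{ij}\leq\nu_j-\nu_i-1\leq p-1$.

\begin{lem}\label{obs}
For every $\cO$-flat coefficient ring $R$ and every $Y\in GL_d(\fS_R)$ such that $\Delta Y$ defines a nilpotent Kisin module, there are polynomials $\ob_{ij}(Y)\in\fS_R$ of degree $<m_{ij}$, compatible with homomorphisms of such rings, with the following properties.

\noindent (i) $\ob_{ij}(Y)\equiv-(Y'Y^{-1})_{ij}\mod(\varpi,u^{m_{ij}})$.

\noindent (ii) If $R$ is reduced, the module is crystalline if and only if all $\ob_{ij}(Y)$ vanish.
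\end{lem}
\begin{proof}
Let $\pi_0\in\cO$ be a conjugate of $\pi$. Put $\varepsilon_l=u^l/\pi_0^{\lfloor l/p\rfloor}$ and
\[\cA=\Bigl\{\sum_{l\geq0}c_l\varepsilon_l\ \Big|\ c_l\in W(k)\otimes R\Bigr\}.\]
This is an $\fm_R$-adically complete ring containing $\fS_R$. We have $\phi(\varepsilon_l)=\pi_0^{l-\lfloor l/p\rfloor}\varepsilon_{pl}$. Hence $\phi$ preserves $\cA$, and $\phi(z)\equiv\sigma(z(0))$ modulo $\fm_R\cA$. Each $u^p-\psi(\pi)$ is $\pi_0$ times a unit of $\cA$, so that $\eta=p/\phi(E)$ lies in $\cA$.

Let $Q\in\cO[u]$ be monic of degree $m\leq p-1$ with roots in $\pi_0\cO$, and divide with remainder: $u^{p-1}\varepsilon_l=Qq_l+r_l$. By homogeneity in $u$ and the roots, $r_l\in\pi_0^{1+l-\lfloor l/p\rfloor}\cO[u]$. For the same reason the coefficient of $\varepsilon_i$ in $q_l$ is divisible by
\[\pi_0^{\delta-\lfloor l/p\rfloor+\lfloor i/p\rfloor},\qquad\delta=l+p-1-m-i\geq0.\]
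The exponent is non-negative because $l\leq i+\delta$, and for fixed $i$ it tends to infinity with $l$. For $i=0$ it is positive unless $l=0$ and $m=p-1$. Summing over $l$ we obtain:

\smallskip
\noindent$(*)$ \emph{For $z\in\cA$, division of $u^{p-1}z$ by $Q$ gives a quotient in $\cA$ and a remainder in $\pi_0(W(k)\otimes R)[u]$. Modulo $\fm_R$, the constant term of the quotient is $z(0)$ if $m=p-1$, and zero otherwise.}

\smallskip
Elements of $\fS_R$ can be divided by $Q$ by Weierstrass division. Now substitute $\Gamma=\Delta Y$ and $N=uC/E$ in (\ref{mono}). The equation becomes
\begin{equation}\label{eqC}
\begin{aligned}
C&=-E\Delta'\Delta^{-1}+\bigl(H_{ij}Z(C)_{ij}/Q_{ij}\bigr)_{ij},\\
Z(C)&=-Y'Y^{-1}+u^{p-1}\eta\,Y\phi(C)Y^{-1}.
\end{aligned}
\end{equation}
If we replace $Z(C)_{ij}/Q_{ij}$ by the quotient of the division with remainder, we get an equation $C=C_0+\Psi(C)$ in $M_d(\cA)$, where $\Psi$ is $R$-linear.

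We claim that $\Psi$ is nilpotent modulo $\fm_R$. Indeed, modulo $\fm_R$ the matrix $\Psi(C)$ depends only on $C(0)$. By $(*)$ its constant term is concentrated in the block where $\nu_i=0$ and $\nu_j=p$. There it is a fixed scalar multiple of the corresponding block of $Y(0)\sigma(C(0))Y(0)^{-1}$. Since $\Delta(0)$ reduces to the projector onto the coordinates with $\nu_i=0$, we find
\[\Psi(C)(0)\equiv\Gamma(0)\,\sigma(C(0))\,Y_1\mod\fm_R,\]
with $Y_1$ independent of $C$. As the Kisin module is nilpotent, $\Gamma(0)\sigma(\Gamma(0))\cdots\sigma^j(\Gamma(0))\equiv0$ for large $j$. This proves the claim.

Thus $1-\Psi$ is bijective, and the modified equation has a unique solution $C\in M_d(\cA)$. We define $\ob_{ij}(Y)$ as the remainder of $Z(C)_{ij}$ on division by $Q_{ij}$. This is functorial, and (i) follows from $(*)$.

For (ii) we may assume $R=\cO'$. Then $\cA[1/p]$ is the ring of bounded functions on the disc $|u|<|\pi|^{1/p}$, which contains the zeros of $E$ but no zero of $\phi^i(E)$ for $i\geq1$. If the remainders vanish, then $C$ solves (\ref{eqC}). So $N=uC/E$ is the solution of (\ref{mono}), and the module is crystalline by (K). Conversely, if the module is crystalline, then $\tilde C=EN/u$ is holomorphic on this disc. Hence $\phi(\tilde C)$ is holomorphic on a larger disc and has entries in $\cA[1/p]$. By (\ref{eqC}) and the holomorphy of $\tilde C$, the remainders of the $Z(\tilde C)_{ij}$ vanish. So $\tilde C$ has entries in $\cA[1/p]$ and $\tilde C=C_0+\Psi(\tilde C)$. It follows that $\tilde C=C$ and $\ob_{ij}(Y)=0$.
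\end{proof}

We call a coefficient ring \emph{smooth} if it is a power series ring over an unramified extension of $\cO$.

\begin{prop}\label{lift}
Let $\fM_R$ be a nilpotent Kisin module of type $\nu$ over $R$. Assume that either

\noindent (a) $R$ is a finite $\F$-algebra and $\fM_R$ is constant, or

\noindent (b) $R$ is reduced and $\cO$-flat and $\fM_R$ is crystalline.

\noindent Then there are a surjection $T\to R$ with $T$ smooth and a crystalline Kisin module $\fM_T$ of type $\nu$ lifting $\fM_R$.
\end{prop}
\begin{proof}
Let $\Delta Y_R$ be the matrix of $\fM_R$, with $Y_R$ constant in case (a). Choose a surjection $T\to R$ from a smooth ring, with kernel $I$, and a lift $Y\in GL_d(\fS_T)$ of $Y_R$. The coefficients of the $\ob_{ij}(Y)$ lie in $I$: in case (a) by Lemma \ref{obs} (i), in case (b) by Lemma \ref{obs} (ii).

Introduce variables $t_{ijl}$ for $1\leq l\leq m_{ij}$ (and each $\tau$), and let $t$ be the matrix with entries $\sum_lt_{ijl}u^l$. The coefficients of the $\ob_{ij}((1+t)Y)$ are power series in these variables over $T$, and there are as many of them as there are variables. We compute their linear terms modulo $\fm_T$ by Lemma \ref{obs} (i). For the coefficient of $u^{l-1}$ we get, up to sign, the coefficient of $u^{l-1}$ in $(t'+[t,Y'Y^{-1}])_{ij}$. This is $l\,t_{ijl}$ plus a combination of variables with last index $<l$. As $l\leq p-1$, the Jacobian is invertible. Hence the equations $\ob_{ij}((1+t)Y)=0$ have a unique solution in $\fm_T$, and likewise in $\fm_R$. The latter solution is $t=0$, so the former lies in $I$. The matrix $\Delta(1+t)Y$ defines the required lift.
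\end{proof}

\subsection{The Galois action}
We normalize the valuation on $\Cb$ by $v(u)=1$. The image of $\xi$ in $\Ob$ then has valuation $1+e/(p-1)$.

\begin{lem}\label{rigid}
Let $\fN,\fN'$ be $\Phi$-stable $k[[u]]$-lattices in an \'etale $\phi$-module $M_1$ over $k((u))$. Assume that $\fN$ has height $\leq p$ and that $\Phi$ is topologically nilpotent on $\fN'$. Let $g\in G_K$ and let $\delta$ be a $g$-semilinear endomorphism of $M_1\otimes\Cb$ commuting with $\Phi$. If $\delta(\fN)\subset\fN'\otimes\xi\Ob$, then $\delta=0$.
\end{lem}
\begin{proof}
The $\Phi$-fixed vectors span $M_1\otimes\Cb$; let $z$ be one of them. The valuation $v_\fN$ defined by $\fN\otimes\Ob$ satisfies $v_\fN(\Phi z)\leq p\,v_\fN(z)+p$. Hence $v_\fN(z)\geq-p/(p-1)\geq-v(\xi)$. So $\delta(z)$ is a $\Phi$-fixed vector of $\fN'\otimes\Ob$, and it vanishes.
\end{proof}

\begin{prop}\label{action}
Let $T$ be smooth and let $\fM_T$ be a nilpotent crystalline Kisin module of type $\nu$. The action of $G_{K_\infty}$ on $V(\fM_T)$ extends to a continuous $T$-linear action of $G_K$ which is crystalline of type $\bfv(\nu)$ at all points. Over every finite quotient of $T$ it satisfies $(\ref{div})$.
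\end{prop}
\begin{proof}
Let $x_1,\dots,x_m$ be the variables of $T$ and $F_j(x)=\prod_{i=1}^j(x-\varpi^i)$. Then $T$ is the inverse limit of the reduced finite flat $\cO$-algebras $T/(F_j(x_1),\dots,F_j(x_m))$. Let $\fM$ be the reduction of $\fM_T$ to one of them. By (K), the representation $V(\fM)[1/p]$ has a unique crystalline extension to $G_K$. It is of type $\bfv(\nu)$, and these extensions are compatible. It suffices to prove (\ref{div}) for $\fM$, for then $G_K$ preserves $\fM\otimes W(\Cb)$ and hence $V(\fM)$.

The Kisin module of a $G_K$-stable lattice in $V(\fM)[1/p]$ is commensurable with $\fM$, by (K). So for given $g$ there is, by (G), a minimal $i\geq0$ with $\varpi^i(g-1)\fM\subset\fM\otimes\xi W(\Ob)$. Suppose $i>0$ and put $\fN=\fM/\varpi\fM$. Then $\varpi^ig$ induces an endomorphism $\delta$ of $\fN\otimes\Cb$ with $\delta(\fN)\subset\fN\otimes\xi\Ob$. By Lemma \ref{rigid}, $\delta=0$. As $\xi$ is not a zero divisor on $\fN\otimes\Ob$, we get $\varpi^i(g-1)\fM\subset\varpi\fM\otimes\xi W(\Ob)$. This contradicts the minimality of $i$.
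\end{proof}

In particular, let $\fM$ be a nilpotent constant lattice of height $\leq p$ over $\F$. By Propositions \ref{lift} and \ref{action}, $V(\fM)$ extends to a representation of $G_K$ satisfying (\ref{div}), and by Lemma \ref{rigid} this extension is unique. This is the way in which a matrix specifies a representation in Corollary \ref{NP}.

\section{The structure of $\GR$}

Let $X$, $M$ and $\mu$ be as in section 3. We define $V$ to be the representation of $G_K$ attached to the nilpotent constant lattice $\fM^+$, and we put $\bfv=\bfv(\mu)$. Both $X$ and $\GRo$ are closed subschemes of the affine Grassmannian of $M$.

\begin{proof}[Proof of Theorem $\ref{main}$]
By Proposition \ref{brick}, it suffices to prove the following.

\noindent\emph{(a) $\GRo\subset X$.}

\noindent\emph{(b) $X\subset\GRo$.}

\noindent\emph{(c) The complete local ring $S$ of $\GR$ at a closed point $x$ is smooth.}

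\emph{Proof of (a):} The ring $S$ is $\cO$-flat, and it is reduced because $\GR$ is reduced and excellent. Let $\Gamma$ be a matrix of the universal Kisin module $\fM_S$. By (K), at every point of $S$ the $i\times i$ minors of $\Gamma$ are divisible by $P_{\mu_1}\cdots P_{\mu_i}$, with a unit quotient for $i=d$. By Weierstrass division the same holds over $S$. So the lattice defined by $x$ has type $\leq\mu$, and by Theorem \ref{lattices} it has type exactly $\mu$.

Hence in each $\tau$-component some entry of $\Gamma/P_{\mu_1}$ is a unit. Row and column operations transform $\Gamma$ into $\mathrm{diag}(P_{\mu_1},\Gamma_1)$, and $\Gamma_1$ has the same properties with respect to $(\mu_2,\dots,\mu_d)$. By induction $\Gamma\in GL_d(\fS_S)\Delta_\mu GL_d(\fS_S)$, and after a change of basis we see that $\fM_S$ has type $\mu$. Therefore every point of $\GRo$ with values in a finite local $\F$-algebra $R$ is a lattice of type $\mu$. By Theorem \ref{lattices} (ii) it lies in $X(R)$.

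\emph{Proof of (b):} Let $R$ be a finite local $\F$-algebra and $\ell\in X(R)$. The lattice $\fM_\ell\subset\fM^+_R$ is nilpotent and constant of type $\mu$. Choose $T\to R$ and $\fM_T$ as in Proposition \ref{lift}. Proposition \ref{action} gives an action of $G_K$ on $V(\fM_T)$, and so a second action on $V(\fM_\ell)=V\otimes_\F R$. This action satisfies (\ref{div}) for $\fM_\ell$, while the original one satisfies (\ref{div}) for $\fM_R^+$. For $g\in G_K$ the difference of the two actions of $g$ thus maps $\fM_\ell$ into $\fM_R^+\otimes\xi\Ob$, and it vanishes by Lemma \ref{rigid}. After lifting the basis of $V$, the pair $(V(\fM_T),\fM_T)$ defines a $T$-valued point of $\GR$, because $T$ is reduced and $\cO$-flat. Its restriction to $R$ lies in $\GRo$ and is the lattice $\fM_\ell$.

\emph{Proof of (c):} By the proof of (a), the module $\fM_S$ is nilpotent, crystalline and of type $\mu$. Choose $T\to S$ and $\fM_T$ as in Proposition \ref{lift}. The action of $G_K$ on $V(\fM_T)\otimes_TS$ from Proposition \ref{action} agrees with the universal action, since by (K) it does so at every point of $S$. Lifting the universal basis to $V(\fM_T)$, we obtain a homomorphism $S\to T$ which is a section of $T\to S$. So $S$ is a retract of a smooth ring. It is therefore formally smooth over $\cO$, and hence smooth.
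\end{proof}

\begin{proof}[Proof of Corollary $\ref{coh}$]
The scheme $\GR$ is proper over $R^\bfv_V$, so each of its points specializes to a closed point of $X$. In particular $R_V^\bfv=0$ if and only if $X=\emptyset$, and we may exclude this case. By Theorem \ref{main} (ii), the morphism $\GR\to\Spec\cO$ is regular. By Popescu's theorem it is locally a limit of smooth morphisms. Hence the smooth base change theorem gives $Rj_*\Z/m=\Z/m$ for the inclusion $j$ of the generic fiber of $\GR\otimes_\cO\bar\Z_p$. This generic fiber is $\Spec(R^\bfv_V\otimes_\cO\bar\Q_p)$. The ring $R^\bfv_V\otimes_\cO\bar\Z_p$ is henselian local with residue field $\bar\F$. So by proper base change the cohomology of $\GR\otimes_\cO\bar\Z_p$ is that of $X\otimes_\F\bar\F$.

For $i=0$, taking Galois invariants gives $\pi_0(\Spec R^\bfv_V[1/p])=\pi_0(X)$. As $R^\bfv_V$ is flat with regular generic fiber, this is the set of irreducible components of $\Spec R_V^\bfv$.
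\end{proof}

\begin{proof}[Proof of Corollary $\ref{NP}$]
Consider a collection of triples $\{i,j,l\}\subset\{1,\dots,m\}$. It is NP-complete to decide whether there is a subset which meets each triple in exactly one element \cite{Sch}, and it is $\#$P-complete to count these subsets \cite{CH}. Define $X\subset\mathbb{P}^m$ by the quadrics $x_i^2-x_0x_i$ for all $i$ and $x_0(x_i+x_j+x_l-x_0)$ for all triples. As $p\geq3$, the scheme $X$ is a finite set of rational points, one for each such subset. We may take $n\leq2r+3+f$, where $r=m+1$. Then $d=O(m^2)$, and (\ref{defPhi}) and $\bfv$ are computed by linear algebra in polynomial time. The claim follows from Corollary \ref{coh}.
\end{proof}

\section{Relation to the theorems of Raynaud and Fontaine--Laffaille}

In this section we assume $eh\leq p-1$, so that all lattices in $\GRo$ have height $\leq p-1$. For $eh<p-1$ the uniqueness of the lattice is the classical phenomenon of \cite{Ra} and \cite{FL}. The following argument also covers the case of equality.

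\begin{proof}[Proof of Proposition $\ref{small}$]
We equip the dual $M^\vee$ with the map $\Phi$ determined by $\langle\Phi x,\Phi y\rangle=u^{p-1}\phi\langle x,y\rangle$. Then duality preserves the lattices of height $\leq p-1$. Assume that $\GRo\neq\emptyset$. To show that it is a reduced rational point we may enlarge $\F$, so we may assume that $M$ contains such a lattice. Among these lattices there are then a maximal one $\fM_{\max}$ and a minimal one $\fM_{\min}$, and they are functorial in $M$ (see \cite{CL}). As $M_R$ is a direct sum of copies of $M$, every lattice of height $\leq p-1$ in $M_R$ lies between $\fM_{\min}\otimes R$ and $\fM_{\max}\otimes R$. So it suffices to show that $U=\fM_{\max}/\fM_{\min}$ vanishes.

Suppose not, and let $m\geq1$ be minimal with $u^mU=0$. The linearization $\phi^*U\to U$ has kernel killed by $u^{p-1}$ and image killed by $u^m$. Hence $pm\leq m+p-1$, that is $m=1$. Then $\phi^*U$ is free over $k[u]/u^p$, and the bound on the kernel shows that $\Phi$ is bijective on $U$. After enlarging $\F$, choose an eigenvalue $\lambda\in\F^\times$ of $\Phi^f$ on $U$.

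It is also an eigenvalue on some $\tau$-component of $\fM_{\max}/u\fM_{\max}$. If $z$ lifts an eigenvector, then $\lim_j(\lambda^{-1}\Phi^f)^jz$ is an eigenvector in $\fM_{\max}$. It generates a copy of the unramified rank one $\phi$-module $M_\lambda$ with $\Phi^f=\lambda$. The residue pairing between $U$ and $\fM_{\min}^\vee/\fM_{\max}^\vee$ is perfect and compatible with $\Phi$. So the same argument embeds $M_{\lambda^{-1}}$ into $M^\vee$, and this gives a surjection $M\to(M_{\lambda^{-1}})^\vee\cong M_\lambda$. The composite $M\to M_\lambda\to M$ has rank one. As $d\geq2$, this contradicts $\End_{G_{K_\infty}}(V)=\F$.
\end{proof}

\begin{thebibliography}{LLLM}
\bibitem[Ba1]{Ba1} R. Bartlett, \emph{On the irreducible components of some crystalline deformation rings}, arXiv:1904.12548.
\bibitem[Ba2]{Ba2} R. Bartlett, \emph{Degenerating products of flag varieties and applications to the Breuil--M\'ezard conjecture}, arXiv:2108.04094.
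\bibitem[BLL]{BLL} R. Bartlett, B. V. Le Hung, B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.
\bibitem[Br]{Br} C. Breuil, \emph{Integral $p$-adic Hodge theory}, Adv. Stud. Pure Math. 36 (2002).
\bibitem[CL]{CL} X. Caruso, T. Liu, \emph{Quasi-semi-stable representations}, Bull. Soc. Math. France 137 (2009).
\bibitem[CN]{CN} M. Chen, S. Nie, \emph{Connectedness of Kisin varieties associated to absolutely irreducible Galois representations}, arXiv:2007.06861.
\bibitem[CH]{CH} N. Creignou, M. Hermann, \emph{Complexity of generalized satisfiability counting problems}, Inform. and Comput. 125 (1996).
\bibitem[FL]{FL} J.-M. Fontaine, G. Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[GLS]{GLS} T. Gee, T. Liu, D. Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. 27 (2014).
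\bibitem[He1]{He1} E. Hellmann, \emph{On the structure of some moduli spaces of finite flat group schemes}, arXiv:0810.5277.
\bibitem[He2]{He2} E. Hellmann, \emph{Connectedness of Kisin varieties for $GL_2$}, arXiv:1008.3071.
\bibitem[Im]{Im} N. Imai, \emph{On the connected components of moduli spaces of finite flat models}, arXiv:0801.1948.
\bibitem[Ki06]{Ki06} M. Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. 253 (2006).
\bibitem[Ki08]{Ki08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Ki09]{Ki09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem[LLLM]{LLLM} D. Le, B. V. Le Hung, B. Levin, S. Morra, \emph{Local models for Galois deformation rings and applications}, arXiv:2007.05398.
\bibitem[PR]{PR} G. Pappas, M. Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).
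\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).
\bibitem[Re]{Re} M. Reineke, \emph{Every projective variety is a quiver Grassmannian}, arXiv:1204.5730.
\bibitem[Ri]{Ri} C. M. Ringel, \emph{The eigenvector variety of a matrix pencil}, arXiv:1703.04097.
\bibitem[Sch]{Sch} T. Schaefer, \emph{The complexity of satisfiability problems}, Proc. 10th ACM Symposium on Theory of Computing (1978).
\bibitem[Va]{Va} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006).
\end{thebibliography}
\end{document}
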